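\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prp}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{thmmain}{Theorem}
\renewcommand{\thethmmain}{\Alph{thmmain}}
\newtheorem{mcor}[thmmain]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cR}{\mathcal{RS}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\aff}{\operatorname{aff}}
\newcommand{\spn}[1]{\langle #1\rangle}
\renewcommand{\labelitemi}{$\circ$}
\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}

\title{Many projectively unique polytopes from products of polygons}
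\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Adiprasito and Ziegler found infinitely many $4$-polytopes with realization
spaces of dimension at most $96$, and infinitely many projectively unique
polytopes of dimension $69$. We give a short elementary proof of both results,
with $24$ in place of $96$ and $4$ in place of $69$. Our polytopes are given by
explicit inequalities: they are products of two regular polygons, truncated by
hyperplanes that pass through six vertices each.
\end{abstract}

\section{Introduction}

The face lattice of a convex polytope usually says little about its shape.
The freedom that remains is measured by the \emph{realization space} $\cR(P)$,
which consists of the vertex coordinates of all polytopes of the same
combinatorial type as $P$. An $n$-gon has $2n$ degrees of freedom, and by work
of Legendre and Steinitz a $3$-polytope with $f_1$ edges has $f_1+6$;
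see \cite[Sec.~1]{AZ} for the history. In these dimensions, then, large
polytopes are flexible. In particular, only finitely many types are
\emph{projectively unique}, that is, have a single realization up to projective
transformations.

\subsection*{Problems}

The corresponding questions in higher dimensions date from the sixties.

\begin{problem}[Perles \& Shephard \cite{PS}]\label{prb:ps}
For which $d$ are there only finitely many combinatorial types of projectively
unique $d$-polytopes?
\end{problem}

\begin{conjecture}[McMullen \& Shephard \cite{McM}]\label{conj:ms}
In dimension $4$ there are exactly eleven types, namely those found by Shephard.
\end{conjecture}

The closest earlier work is the following theorem. Its two parts are the
concluding Main Theorems~9 and~10 of Adiprasito's thesis, and they are the
results that we reprove.

\begin{theorem}[Adiprasito \& Ziegler {\cite[Ch.~5]{A}, \cite{AZ}}]\label{thm:az}
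\mbox{}
\begin{enumerate}
\item For every $d\ge4$, infinitely many combinatorial types of $d$-polytopes
$P$ satisfy $\dim\cR(P)\le d(d+1)+76$.
\item For every $d\ge69$, infinitely many combinatorial types of $d$-polytopes
are projectively unique.
\end{enumerate}
\end{theorem}

Their construction, the only earlier one we know of, grows a cubical complex in
$S^4$ layer by layer. Estimates in spherical geometry show that each new layer
exists. Convex position comes from an extension of the
Alexandrov--van Heijenoort theorem to manifolds with boundary; an alternative
by reciprocal diagrams is sketched in \cite{AZ}. Part~(b) also requires a rigid
configuration of $64$ points, a cone construction, and a Lawrence extension at
each of these points. This accounts for the dimension $69$.

\subsection*{Main Results}

\begin{thmmain}\label{thm:main}
For every $N\ge2510$ there is a projectively unique $4$-polytope with exactly
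$N$ facets.
\end{thmmain}

Polarity and pyramids turn this into the following statement.

\begin{mcor}\label{cor:main}
For every $d\ge4$ and every $N\ge d+2506$ there is a projectively unique
$d$-polytope $P$ with exactly $N$ vertices and with $\dim\cR(P)\le d(d+1)+4$.
\end{mcor}

Corollary~\ref{cor:main} contains both parts of Theorem~\ref{thm:az}. It also
shows that the answer to Problem~\ref{prb:ps} is ``exactly for $d\le3$'', and
that Conjecture~\ref{conj:ms} is false. We have not tried to minimize the number
$2510$, and our smallest examples are larger than those of \cite{A,AZ}. The proof
uses only linear algebra and the first properties of faces of polytopes.

\subsection*{Ansatz}

We intersect the product of two regular $n$-gons with further halfspaces, so
that existence and convexity are automatic. The vertices of the product form an
$n\times n$ grid. Each new hyperplane passes through six nearby grid points,
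which form a triangular prism, and these points have to lie on a hyperplane in
every realization. About $8n$ such conditions force the realization to come from
a product of two affinely regular polygons. Since the grid has $n^2$ points,
there is room to impose the conditions in separate places.

The idea of using facets of a $4$-polytope to force lines in a $2$-face to be
concurrent is familiar from Richter-Gebert's universality theorem \cite{RG}.
Below \cite{Below} and Dobbins \cite{Dobbins} showed that one can even fix the
projective type of one face. We need to fix the whole polytope, and do not use
their results. The description of affinely regular polygons in
Lemma~\ref{lem:polygon} is essentially Coxeter's \cite{Cox}, and the behavior of
projective uniqueness under polarity and pyramids is classical \cite{McM}. We
include the proofs of both.

\subsection*{Outline of the paper}

Section~\ref{sec:setup} fixes notation and proves the lemma on polygons.
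The polytopes are defined in Section~\ref{sec:constr}. We prove
Theorem~\ref{thm:main} in Section~\ref{sec:unique} and
Corollary~\ref{cor:main} in Section~\ref{sec:higher}.

\section{Set-up}\label{sec:setup}

\begin{definition}[Realizations, projective uniqueness]\label{def:pu}
A \emph{realization} of a $d$-polytope $P\subset\R^d$ is a $d$-polytope
$P'\subset\R^d$ together with an isomorphism $F\mapsto F'$ from the face lattice
of $P$ to that of $P'$. The vertex tuples $(v')_v$ of all realizations form the
semialgebraic set $\cR(P)$. We call $P$ \emph{projectively unique} if for every
realization there is a linear automorphism of $\R^{d+1}$ that maps $(v',1)$ to a
positive multiple of $(v,1)$, for each vertex $v$ of $P$. The induced projective
transformation is then defined on all of $P'$ and maps each face $F'$ onto $F$.
\end{definition}

We regard $\R^d$ as a subset of $\RP^d$, and write $\spn{F}$ for the projective
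subspace spanned by $F$. The following standard facts will be used freely.
\begin{itemize}
\item Every face $F$ of $P$ satisfies $F=P\cap\spn{F}$. In particular, distinct
faces have distinct spans.
\item Every vertex is the intersection of the spans of the facets containing it.
\item The lines spanned by three distinct edges of a convex polygon have no
common point, not even at infinity. (No three vertices of the polar polygon are
collinear.)
\end{itemize}

Given $n\ge5$, put $\theta:=2\pi/n$ and $p_t:=(\cos t\theta,\sin t\theta)$ for
$t\in\R/n\Z$. The points $p_i$ with $i\in\Z_n$ are the vertices of a regular
polygon $G$.

\begin{lemma}[cf.\ Coxeter \cite{Cox}, Fisher \& Jamison \cite{FJ}]\label{lem:polygon}
Let $x_i$, $i\in\Z_n$, be the vertices of a convex $n$-gon in $\R^2$, in cyclic
order. Suppose that
\begin{equation}\label{eq:par}
x_{i+w+1}-x_{i-1}\quad\text{is parallel to}\quad x_{i+w}-x_i
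\qquad\text{for all } i\in\Z_n,\ w\in\{1,2\}.
\end{equation}
Then there is an affine automorphism of $\R^2$ that maps $x_i$ to $p_i$ for all $i$.
\end{lemma}

\begin{proof}
Put $u_i:=x_{i+1}-x_i$. Any two consecutive vectors $u_i,u_{i+1}$ are linearly
independent. The case $w=1$ gives numbers $\lambda_i$ with
$u_{i-1}+u_{i+1}=\lambda_iu_i$. By the case $w=2$, the vector
\[
u_{i-1}+u_i+u_{i+1}+u_{i+2}=\lambda_iu_i+\lambda_{i+1}u_{i+1}
\]
is a multiple of $u_i+u_{i+1}$. Hence all $\lambda_i$ have the same value
$\lambda$.

Let $\Phi$ be the linear map with $\Phi u_0=u_1$ and $\Phi u_1=u_2$. The
recursion $u_{i+1}=\lambda u_i-u_{i-1}$ gives $\Phi u_i=u_{i+1}$ for all $i$. So
$\Phi^n$ is the identity, and averaging yields a $\Phi$-invariant inner product.
For this inner product, $x\mapsto x_1+\Phi(x-x_0)$ is an isometry that takes each
$x_i$ to $x_{i+1}$. Our convex polygon therefore has equal sides and equal
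angles, so it is regular.
\end{proof}

\section{Truncated products of polygons}\label{sec:constr}

From now on, $n>250$ is an integer coprime to $10$. We write points of
$\R^4=\R^2\times\R^2$ as $(x,y)$. The vertices $v_{k,l}:=(p_k,p_l)$ of
$G\times G$ are called \emph{grid points}.

\subsection{A single cut}

For $i\in\Z_n$ and $w\in\{0,1,2\}$, consider the affine function
\[
h_{i,w}(x):=\frac{\cos\frac{w\theta}{2}-x\cdot p_{i+w/2}}
                 {\cos\frac{w\theta}{2}-\cos\frac{(w+2)\theta}{2}}
\]
on $\R^2$. Its value at $p_k$ is a strictly increasing function of the distance
from $k$ to $i+w/2$ in $\R/n\Z$, and
\begin{equation}\label{eq:values}
h_{i,w}(p_i)=h_{i,w}(p_{i+w})=0,\qquad
h_{i,w}(p_{i-1})=h_{i,w}(p_{i+w+1})=1.
\end{equation}
Thus $h_{i,w}(p_k)$ is negative only if $w=2$ and $k=i+1$. We also record that
\begin{equation}\label{eq:bounds}
h_{i,2}(p_{i+1})=-\frac{1}{1+2\cos\theta}>-1,\qquad
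h_{i,0}(p_{i\pm2})=2+2\cos\theta>2.
\end{equation}

\begin{definition}[Cuts, anchors and boxes]
The \emph{horizontal cut} of \emph{width} $w\in\{1,2\}$ at \emph{position}
$(i,j)\in\Z_n^2$ is the inequality
\[
h_{i,w}(x)+h_{j,0}(y)\ \ge\ 1 .
\]
Its \emph{anchors} are the six grid points
\[
v_{i-1,j},\quad v_{i+w+1,j},\quad v_{i,j\pm1},\quad v_{i+w,j\pm1};
\]
see Figure~\ref{fig:cuts}. The \emph{vertical cut} of width $w$ at $(i,j)$ is
$h_{i,0}(x)+h_{j,w}(y)\ge1$, with anchors $v_{i,j-1}$, $v_{i,j+w+1}$,
$v_{i\pm1,j}$, $v_{i\pm1,j+w}$. In both cases the anchors lie in the \emph{box}
$\{v_{i+a,j+b}:-1\le a,b\le3\}$ of the cut.
\end{definition}

\begin{figure}[ht]
\[
\begin{array}{r|cccc}
j+1&\cdot&\bullet&\bullet&\cdot\\
j&\bullet&\times&\times&\bullet\\
j-1&\cdot&\bullet&\bullet&\cdot\\ \hline
&i-1&\ \ i\ \ &i+1&i+2
\end{array}
\qquad\quad
\begin{array}{r|ccccc}
j+1&\cdot&\bullet&\times&\bullet&\cdot\\
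j&\bullet&\times&\times&\times&\bullet\\
j-1&\cdot&\bullet&\times&\bullet&\cdot\\ \hline
&i-1&\ \ i\ \ &i+1&i+2&i+3
\end{array}
\]
\caption{Horizontal cuts of width $1$ and $2$. Anchors are marked $\bullet$, and
grid points that are cut off are marked $\times$. A cut of width $2$ also creates
two new vertices, which we shall not need to describe.}
\label{fig:cuts}
\end{figure}

\begin{lemma}\label{lem:cut}
The anchors of a cut span the hyperplane on which it holds with equality. Every
grid point outside its box satisfies it strictly.
\end{lemma}

\begin{proof}
By symmetry we may assume that the cut is horizontal. By \eqref{eq:values},
equality holds at the anchors. The four anchors $v_{i-1,j}$, $v_{i+w+1,j}$,
$v_{i,j-1}$, $v_{i,j+1}$ are affinely independent, because
$p_{i-1}\ne p_{i+w+1}$ and $p_{j-1},p_j,p_{j+1}$ are not collinear.

Let $v_{k,l}$ lie outside the box. If $k\notin\{i-1,\dots,i+3\}$, then
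$h_{i,w}(p_k)>1$ and $h_{j,0}(p_l)\ge0$. If $l\notin\{j-1,\dots,j+3\}$, then
$h_{i,w}(p_k)>-1$ and $h_{j,0}(p_l)>2$, by \eqref{eq:bounds}.
\end{proof}

\subsection{Placing the cuts}

\begin{definition}[The polytopes $X_{n,r}$]
Let $0\le r\le n$. For each $s\in\Z_n$, place at position $(s,\,50s+5t)$
\begin{itemize}
\item a horizontal cut of width $1$ for $t=0,1,2$, and one of width $2$ for $t=3$;
\item a vertical cut of width $1$ for $t=4,5,6$, and one of width $2$ for $t=7$.
\end{itemize}
For $s=1,\dots,r$ and $t=8$, place one more horizontal cut of width $1$. Let
$X=X_{n,r}$ be the set of points of $G\times G$ that satisfy these $8n+r$ cuts.
\end{definition}

The last $r$ cuts serve only to adjust the number of facets. For an infinite
family it suffices to take $r=0$.

\begin{lemma}\label{lem:place}
\mbox{}
\begin{enumerate}
\item The boxes of the cuts are pairwise disjoint.
\item Each row $\Z_n\times\{j\}$ and each column $\{i\}\times\Z_n$ contains the
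positions of at least three horizontal cuts of width $1$, and of a horizontal cut
of width $2$. The same holds for vertical cuts.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that the boxes for $(s,t)$ and $(\tilde s,\tilde t)$ meet. Then there are
integers $a,b\in[-4,4]$ with $s-\tilde s\equiv a$ and
$50a+5(t-\tilde t)\equiv b$ modulo $n$. The two sides of the last congruence
differ by at most $244<n$, so they are equal. Reducing modulo $5$ gives $b=0$.
Then $10a=\tilde t-t$ gives $a=0$ and $t=\tilde t$, which proves (a).

As $50$ is invertible modulo $n$, the $n$ positions belonging to a fixed $t\le7$
meet each row and each column exactly once. This proves (b).
\end{proof}

We use nothing else about the positions. The assertions of Lemma~\ref{lem:place}
are unchanged when the two factors of $G\times G$ are exchanged, so we may argue
``by symmetry'' below. Intersecting $X$ with faces of $G\times G$ gives the
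following faces of $X$:
\begin{align*}
R_j&:=X\cap\big(G\times\{p_j\}\big), &
B_j&:=X\cap\big(G\times[p_j,p_{j+1}]\big),\\
S_i&:=X\cap\big(\{p_i\}\times G\big), &
A_i&:=X\cap\big([p_i,p_{i+1}]\times G\big).
\end{align*}
By an \emph{anchor} we now mean an anchor of any of the $8n+r$ cuts.

\begin{prp}\label{prp:faces}
The set $X$ is a $4$-polytope, every anchor is a vertex of $X$, and the $R_j$ and
$S_i$ are $2$-faces. There are $10n+r$ facets: the $A_i$, the $B_j$, and one for
each cut. The hyperplane of every facet is spanned by the anchors in that facet.
\end{prp}

\begin{proof}
By Lemmas~\ref{lem:cut} and~\ref{lem:place}(a), an anchor satisfies all cuts.
Being a vertex of $G\times G$, it is a vertex of $X$. Three horizontal cuts of
width $1$ in row $j-1$ provide six anchors in $R_j$, and these span the plane
$\R^2\times\{p_j\}$. So $R_j$ is a $2$-face, the anchors in
$B_j\supset R_j\cup R_{j+1}$ span a hyperplane, and
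$X\supset R_0\cup R_1\cup R_2$ has dimension $4$. The claims on $S_i$ and $A_i$
follow by symmetry.

Together with Lemma~\ref{lem:cut}, this shows that each of the $2n+8n+r$
inequalities describing $X$ defines a facet spanned by anchors. These facets are
distinct, since the hyperplane of a cut contains no grid point outside its box,
whereas a facet of $G\times G$ contains $2n>25$ grid points.
\end{proof}

In particular, if there is a horizontal cut of width $1$ at $(i,j)$, then the two
edges $[v_{i,j\pm1},v_{i+1,j\pm1}]$ of $G\times G$ are edges of $X$.

\section{Many projectively unique 4-polytopes}\label{sec:unique}

Fix a realization $X'$ of $X$. We first recover the product structure in $X'$,
then the shape of the two factors, and finally all vertices.

\subsection{Recovering the product}

\begin{lemma}\label{lem:lines}
There are lines $L$ and $M$ in $\RP^4$ such that, for all $i$ and $j$,
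\[
L\subset\spn{R_j'},\qquad M\subset\spn{S_i'},\qquad
M\cap\spn{R_j'}=\emptyset,\qquad L\cap\spn{S_i'}=\emptyset .
\]
\end{lemma}

\begin{proof}
Fix $j$, and choose three horizontal cuts of width $1$ at positions $(i_\nu,j)$,
$\nu=1,2,3$. Let $C_\nu$ be their facets, and put
$e_\nu^\pm:=[v_{i_\nu,j\pm1},v_{i_\nu+1,j\pm1}]$. Let $\ell_\nu^\pm$ be the line
spanned by the edge $(e_\nu^\pm)'$ of $X'$. The $e_\nu^+$ are three distinct edges
of the polygon $R_{j+1}$, so
\begin{equation}\label{eq:three}
\ell_1^+\cap\ell_2^+\cap\ell_3^+=\emptyset .
\end{equation}

Both $e_\nu^+$ and $e_\nu^-$ lie in the two facets $A_{i_\nu}$ and $C_\nu$. Hence
$\ell_\nu^+$ and $\ell_\nu^-$ lie in the projective plane
$\spn{A_{i_\nu}'}\cap\spn{C_\nu'}$, and so they have a common point $z_\nu$. The
points $z_1,z_2,z_3$ belong to $\spn{R_{j-1}'}\cap\spn{R_{j+1}'}$, and by
\eqref{eq:three} they are not all equal. Thus there is a line $L_j$ with
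\[
L_j\ \subset\ \spn{R_{j-1}'}\cap\spn{R_{j+1}'}
\ \subset\ \spn{B_{j-1}'}\cap\spn{B_j'}\ =\ \spn{R_j'} .
\]
Since distinct planes share at most a line, we get
\[
\spn{R_{j-1}'}\cap\spn{R_j'}=L_j=\spn{R_j'}\cap\spn{R_{j+1}'} .
\]
This holds for every $j$, so all $L_j$ are the same line $L$. By symmetry, the
planes $\spn{S_i'}$ contain a common line $M$. Note that $M$ lies in every
hyperplane $\spn{A_i'}$.

Finally, the facet $A_{i_\nu}$ contains $e_\nu^+$ but not $R_{j+1}$, so
$\spn{A_{i_\nu}'}\cap\spn{R_{j+1}'}=\ell_\nu^+$. Therefore $M\cap\spn{R_{j+1}'}$
is contained in all three lines $\ell_\nu^+$, and is empty by \eqref{eq:three}.
The last claim follows by symmetry.
\end{proof}

\begin{prp}\label{prp:product}
There are an affine chart $\R^2\times\R^2$ of $\RP^4$ and two convex $n$-gons in
$\R^2$, with vertices $(x_i)_{i\in\Z_n}$ and $(y_j)_{j\in\Z_n}$ in cyclic order,
such that in this chart $v_{i,j}'=(x_i,y_j)$ for every anchor $v_{i,j}$.
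\end{prp}

\begin{proof}
The lines $L$ and $M$ of Lemma~\ref{lem:lines} are disjoint, so they span a
hyperplane $H$. A plane contained in $H$ would meet $M$. Hence
$\spn{R_j'}\cap H=L$. Moreover $L\cap X'\subset R_0'\cap R_1'=\emptyset$. It
follows that the polygons $R_j'$ are disjoint from $H$. By symmetry,
$\spn{S_i'}\cap H=M$ and the $S_i'$ are disjoint from $H$.

Identify $\RP^4\setminus H$ with $\R^2\times\R^2$ in such a way that $L$ and $M$
are the lines at infinity of $\R^2\times\{0\}$ and $\{0\}\times\R^2$,
respectively. Omitting points at infinity, we then have
\[
\spn{R_j'}=\R^2\times\{y_j\},\qquad
\spn{S_i'}=\{x_i\}\times\R^2,\qquad
\spn{A_i'}=\aff\{x_i,x_{i+1}\}\times\R^2
\]
for pairwise distinct points $x_i$ and pairwise distinct points $y_j$. An anchor
$v_{i,j}$ lies in $S_i\cap R_j$, so $v_{i,j}'=(x_i,y_j)$.

It remains to check convexity. Fix $i$, and let $k$ be such that
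$\{k,k+1\}\cap\{i,i+1\}=\emptyset$. A horizontal cut of width $1$ in column $k$
provides an edge $e=[v_{k,l},v_{k+1,l}]$ of $X$ between two anchors. As
$e'\subset R_l'$ avoids $H$, it appears in our chart as the segment
$[x_k,x_{k+1}]\times\{y_l\}$. As $e$ is disjoint from $A_i$, the edge $e'$ is
disjoint from $\spn{A_i'}$. So $[x_k,x_{k+1}]$ does not meet the line
$\aff\{x_i,x_{i+1}\}$. The whole path $x_{i+2},x_{i+3},\dots,x_{i-1}$ therefore
lies strictly on one side of this line. Thus $[x_i,x_{i+1}]$ is an edge of
$\conv\{x_k:k\in\Z_n\}$ for every $i$, as required. The claim for the $y_j$
follows by symmetry.
\end{proof}

\subsection{Recovering the factors}

\begin{prp}\label{prp:anchors}
There is a projective transformation $T$ of $\RP^4$ such that $T(v')=v$ for every
anchor $v$.
\end{prp}

\begin{proof}
We work in the chart of Proposition~\ref{prp:product}. Given $i\in\Z_n$ and
$w\in\{1,2\}$, Lemma~\ref{lem:place}(b) provides a horizontal cut of width $w$ at
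some position $(i,j)$. The corresponding facet of $X'$ spans a hyperplane that
meets the chart. It has an equation $f(x)+g(y)=c$, where $f$ and $g$ are linear
forms, not both zero. Inserting the six anchors gives
\[
f(x_{i-1})=f(x_{i+w+1})=c-g(y_j),\qquad
f(x_i)=f(x_{i+w})=c-g(y_{j\pm1}).
\]
If $f$ were zero, then $g$ would take the value $c$ at the non-collinear points
$y_{j-1},y_j,y_{j+1}$, and would be zero as well. So the kernel of $f$ is a line.
It contains both $x_{i+w+1}-x_{i-1}$ and $x_{i+w}-x_i$.

Hence the $x_i$ satisfy \eqref{eq:par}, and by symmetry so do the $y_j$.
Lemma~\ref{lem:polygon} gives affine automorphisms $\alpha$ and $\beta$ of $\R^2$
with $\alpha(x_i)=p_i$ and $\beta(y_j)=p_j$. Let $T$ be the change of coordinates
to our chart, followed by $\alpha\times\beta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
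Let $T$ be as in Proposition~\ref{prp:anchors}. For every facet $F$ of $X$, the
hyperplane $T\spn{F'}$ contains all anchors in $F$, and so it equals $\spn{F}$ by
Proposition~\ref{prp:faces}. Since vertices are intersections of facet
hyperplanes, $T(v')=v$ holds for \emph{all} vertices $v$ of $X$.

Let $\widehat T$ be a linear automorphism of $\R^5$ that induces $T$, so that
$\widehat T(v',1)=\mu_v(v,1)$ with $\mu_v\neq0$. We have to check the signs of
the $\mu_v$. Fix $i$, and let $\varphi$ be a linear form on $\R^5$ that vanishes
on $A_i\times\{1\}$ and is positive on the rest of $X\times\{1\}$. Then
$\varphi\circ\widehat T$ defines the hyperplane $\spn{A_i'}$. So the numbers
$\varphi(\widehat T(v',1))=\mu_v\,\varphi(v,1)$, and with them the $\mu_v$, have
the same sign for all vertices $v\notin A_i$. A vertex lies in at most two of the
$n$ facets $A_i$, so any two vertices avoid a common $A_i$. Hence all $\mu_v$
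have the same sign, and one of $\pm\widehat T$ is a map as in
Definition~\ref{def:pu}. This proves that $X_{n,r}$ is projectively unique.

Given $N\ge2510$, let $n$ be the largest integer coprime to $10$ with $10n\le N$,
and put $r:=N-10n$. Then $n\ge251$ and $0\le r<40$, and $X_{n,r}$ has $N$ facets.
\end{proof}

\section{Higher dimensions and realization spaces}\label{sec:higher}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:main}}]
By Definition~\ref{def:pu}, a polytope $P$ is projectively unique if and only if
every pointed polyhedral cone with the face lattice of the cone over
$P\times\{1\}$ is linearly isomorphic to that cone, compatibly with the labels of
the faces. This property passes to the dual cone, by transposing the isomorphism.
Theorem~\ref{thm:main} and polarity therefore give a projectively unique
$4$-polytope $Y$ with $N-d+4\ge2510$ vertices. We may assume that $0\in Y$.

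Let $P$ be the $(d-4)$-fold pyramid over $Y$. It has dimension $d$ and $N$
vertices. Any realization $P'$ is a $(d-4)$-fold pyramid over a realization $Y'$
of $Y$ in a $4$-dimensional affine subspace. The cone over $P'$ is the direct sum
of the cone over $Y'$ and $d-4$ rays. So the isomorphism between the cones over
$Y'$ and $Y$ extends to the cones over $P'$ and $P$, and $P$ is projectively
unique.

Moreover, $Y'$ is the image of $Y$ under a projective map that is defined on $Y$,
and in particular at $0$. Such a map has the form $z\mapsto z/(1+c\cdot z)$ with
$c\in\R^4$, followed by an injective affine map. Thus $P'$ arises from $P$ by
applying $z\mapsto z/(1+c\cdot z)$ to the vertices of $Y$, keeping the apices
fixed, and then applying an affine automorphism of $\R^d$. Consequently $\cR(P)$
is the image of a semialgebraic subset of $\R^4\times\R^{d(d+1)}$ under a rational
map, and $\dim\cR(P)\le d(d+1)+4$.
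\end{proof}

\end{document}
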